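# The tree packing conjecture holds asymptotically for all trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gyárfás conjectured in 1976 that any trees $T_1,\dots,T_n$ with $|V(T_i)|=i$ pack into $K_n$. We prove the conjecture asymptotically, with no restriction on the trees: they pack into $K_{(1+o(1))n}$. This was previously known only for maximum degree $O(n/\log n)$. More generally, stars are asymptotically the hardest trees to pack: if a family of stars packs into $K_n$, then any family of trees of the same sizes packs into $K_{(1+o(1))n}$.

## 1. Introduction

A family of graphs *packs* into $G$ if $G$ contains pairwise edge-disjoint copies of its members. The tree packing conjecture of Gyárfás [13] states that any trees $T_1,\dots,T_n$ with $|V(T_i)|=i$ pack into $K_n$. There are three main lines of partial results.

**The smallest trees.** Bollobás [3] packed the smallest $\lfloor n/\sqrt2\rfloor$ trees. He observed that the Erdős–Sós conjecture would improve this to $\lfloor\sqrt3\,n/2\rfloor$, and that conjecture was proved in 2026 (see [21]). These trees cover about three quarters of the edges of $K_n$.

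**The largest trees.** Hobbs, Bourgeois and Kasiraj [15] packed the largest three trees. For large $n$, Żak [23] packed five and Cisiński and Żak [8] packed seven. Balogh and Palmer [2] packed the largest $n^{1/4}/10$ into $K_{n+1}$. Janzer and Montgomery [16] packed the largest $cn$ into $K_n$, for a small constant $c>0$.

**Restricted degrees.** For bounded-degree trees, Böttcher, Hladký, Piguet and Taraz [4] proved an asymptotic version, and Joos, Kim, Kühn and Osthus [17] proved the exact statement for large $n$. For maximum degree at most $cn/\log n$, the asymptotic version is due to Ferber and Samotij [10], and the exact version to Allen, Böttcher, Clemens, Hladký, Piguet and Taraz [1]. As explained in [1], the random packing methods used there break down above this degree.

The preprint [5] announces an algebraic proof of the whole conjecture. To our knowledge it has not been verified, and later work such as [7] still treats the statement as a conjecture. We do not use it.

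Janzer and Montgomery [16, Section 1] raised the problem of proving the asymptotic version without a degree bound, or, as a first step, with a linear degree bound. We solve this problem.

**Theorem 1.** *For every $\varepsilon\in(0,1)$ and all sufficiently large $n$, any trees $T_1,\dots,T_n$ with $|V(T_i)|=i$ pack into $K_{\lfloor(1+\varepsilon)n\rfloor}$, and $T_1,\dots,T_{\lfloor(1-\varepsilon)n\rfloor}$ pack into $K_n$.*

In fact we determine, asymptotically, all sequences of sizes that guarantee a packing. Call a finite sequence of nonnegative integers *$n$-admissible* if its sum is at most $\binom n2$ and, for each $j\le n$, any $j$ of its terms sum to at most
$$(n-1)+(n-2)+\dots+(n-j).$$
This expression counts the edges of $K_n$ that meet $j$ given vertices. So admissibility is necessary for stars with these numbers of edges to pack into $K_n$. By a theorem of Lin and Shyu [19], it is also sufficient for stars.

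**Theorem 2.** *For every $\varepsilon\in(0,1)$ and all sufficiently large $n$, every family of trees whose numbers of edges form an $n$-admissible sequence packs into $K_{\lfloor(1+\varepsilon)n\rfloor}$.*

The sequence $0,1,\dots,n-1$ is $n$-admissible, so Theorem 1 follows by applying Theorem 2 with $n$ and with $\lfloor(1-\varepsilon)n\rfloor$.

Any sequence with terms at most $n$ and sum at most $\binom{2n+1}2$ is $(2n+1)$-admissible. This gives an asymptotic form of Ringel's conjecture in which the trees may all be different.

**Corollary 3.** *Any family of trees with at most $n$ edges each, and at most $\binom{2n+1}{2}$ edges in total, packs into $K_{(2+o(1))n}$.*

The proofs of Ringel's conjecture for large $n$ [18, 20] concern copies of a single tree. The version for different trees in [1] requires maximum degree $O(n/\log n)$.

We also obtain the asymptotic form of a conjecture of Gerbner, Keszegh and Palmer [11], using an argument of Gyárfás [12].

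**Corollary 4.** *In Theorem 2, the complete graph may be replaced by any graph $G$ with $\chi(G)\ge(1+\varepsilon)n$.*

*Proof.* Colour $G$ properly with $\chi(G)$ colours, and pack the trees into the complete graph on the set of colours. By a theorem of Gyárfás, Szemerédi and Tuza [14], every tree whose vertices are labelled with distinct colours has a copy in $G$ respecting the labels. The copies obtained in this way use disjoint sets of colour pairs, so they are edge-disjoint. ∎

### Outline of the proof

Every tree has a small *skeleton* whose removal leaves components of bounded size. The skeleton contains all vertices of large degree. We place it in a small part of the host graph and spread the rest of the tree out. On a large scale, a tree with a proportion $p$ of its edges at the skeleton then looks like a mixture of a star with a prescribed centre, with weight $p$, and a path, with weight $1-p$.

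Stars and paths can be packed explicitly [13, 22]. The difficulty is that the star part and the path part of one tree must be spread over the same vertices. The key observation is that a suitable explicit packing is stable: switching one object between star and path hardly changes where that object is spread. Making these choices independently at random therefore gives a fractional packing of the mixtures (Lemma 6). We refine it to a design on a bounded number of blocks (Lemma 7).

The trees are then embedded in three stages: the skeletons by a balanced greedy procedure, their children by edge colouring, and the remaining vertices by a hypergraph matching.

## 2. Tools

We use König's theorem that a bipartite multigraph of maximum degree at most $\Delta$ decomposes into $\Delta$ matchings. We also use Chernoff's bound, and Hoeffding's inequality in the following form. The sum of $m$ values sampled without replacement from a list of numbers in $[0,\kappa]$ exceeds its mean by $z$ with probability at most $\exp(-2z^2/(m\kappa^2))$.

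Our one substantial tool is the following theorem of Delcourt and Postle [9, Theorem 1.16, with no forbidden configurations]. The *codegree* of two distinct vertices is the number of edges containing both.

**Theorem 5.** *For every integer $r\ge2$ and $\beta\in(0,1)$ there is $\alpha>0$ such that the following holds for all sufficiently large $D$. Let $\mathcal H$ be a multi-hypergraph on $\mathcal C\sqcup\mathcal R$ in which every edge has at most $r$ vertices, exactly one of them in $\mathcal C$. Suppose that vertices of $\mathcal C$ have degree at least $(1+D^{-\alpha})D$, vertices of $\mathcal R$ have degree at most $D$, and all codegrees are at most $D^{1-\beta}$. Then $\mathcal H$ has a matching covering $\mathcal C$.*

We write $[k]=\{1,\dots,k\}$ and $x_+=\max(x,0)$.

## 3. A fractional packing

Let $h\le k$. For $t\in[h]$ let $a_t,b_t,c_t$ be positive integers, and put $s_t=a_t+b_t+c_t$. We call this list of triples *$k$-good* if, for every $j\le h$, any $j$ of the numbers $s_t$ sum to at most $\sum_{i=1}^j(k-i-2)_+$.

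**Lemma 6.** *Given a $k$-good list, there are rational probability distributions $\pi_t$, for $t\in[h]$, with the following properties. Each $\pi_t$ is supported on ordered pairs of distinct elements of $[k]\setminus\{t\}$, and $\pi_t(x,y)=\pi_t(y,x)$. Put $\pi_t(x)=\sum_y\pi_t(x,y)$ and $\lambda_{tx}=a_t\pi_t(x)$, with $\lambda_{tx}=0$ for $t>h$. Then*
$$s_t\pi_t(x)\le1\qquad(t\in[h],\ x\in[k]),\tag{1}$$
$$\lambda_{xy}+\lambda_{yx}+2\sum_{t\in[h]}(b_t+c_t)\pi_t(x,y)\le1\qquad(x\ne y).\tag{2}$$

*Proof.* Put $p_t=a_t/s_t$ for $t\le h$, and $p_t=s_t=0$ for $h<t\le k$. Call $\sigma\in\mathbb R_{\ge0}^k$ *feasible* if for each $t\in[k]$ there is a nonnegative weighting $\nu_t$ of the edges of $K_k$, of total weight $\sigma_t$ and vanishing on the edges at $t$, such that
$$\mu_t(x):=\tfrac12\sum_y\nu_t(xy)\le1,\qquad p_x\mu_x(y)+p_y\mu_y(x)+\sum_t(1-p_t)\nu_t(xy)\le1\tag{3}$$
for all $t$ and all $x\neq y$. The feasible vectors form a convex set that is closed under decreasing coordinates.

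It suffices to show that $s=(s_1,\dots,s_k)$ is feasible. The constraints are linear with rational coefficients, so they then have a rational solution, and $\pi_t(x,y)=\nu_t(xy)/(2s_t)$ satisfies (1) and (2).

We first show that $\sigma^*=((k-t-2)_+)_{t\in[k]}$ is feasible.

*A random packing.* Independently label each $t\in[k]$ *left*, *right* or *middle*, with probabilities $p_t/2$, $p_t/2$ and $1-p_t$. List the left elements in increasing order, then the middle elements in increasing order, then the right elements in decreasing order. Obtain $\Lambda_t$ from this list by deleting the left and right elements smaller than $t$. Let $d_t$ be one more than the number of middle elements smaller than $t$. Then $\Lambda_t$ has $k-t+d_t$ entries.

Let $G_t$ be the set of pairs whose positions in $\Lambda_t$ differ by at least $d_t$. Then $E(K_k)=G_1\supseteq G_2\supseteq\cdots$, and the disjoint sets $E_t=G_t\setminus G_{t+1}$ are as follows.

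- If $t$ is left, it is the first entry of $\Lambda_t$, and $E_t$ joins it to the last $k-t$ entries.
- If $t$ is right, it is the last entry of $\Lambda_t$, and $E_t$ joins it to the first $k-t$ entries.
- If $t$ is middle, $E_t$ consists of the pairs in positions $j$ and $j+d_t$, for $1\le j\le k-t$.

Thus each step removes a row, a column or a diagonal from a triangular array. This is a variant of the adjacency-matrix construction of Zaks and Liu [22].

*Stability.* Fix $t\le k-3$. Neither $d_t$ nor the list $\Lambda_t-t$ depends on the label of $t$. Let $U_t$ and $U_t'$ be the sets of the first and the last $k-t-1$ entries of $\Lambda_t-t$.

Consider the $k-t$ pairs that would form $E_t$ if $t$ were relabelled middle. Let $H_t$ consist of those whose earlier entry is in $U_t$ and whose later entry is in $U'_t$. Each of these two requirements excludes one pair, so $|H_t|\ge k-t-2$. No pair of $H_t$ contains $t$. Moreover, $U_t$, $U'_t$ and $H_t$ are independent of the label of $t$.

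Put $\nu_t(xy)=\Pr(xy\in H_t)$, and put $\nu_t=0$ for $t>k-3$. For $t\le k-3$ we have
$$\mu_t(x)\le\tfrac12\big(\Pr(x\in U_t)+\Pr(x\in U'_t)\big)\le1.$$
By independence,
$$\Pr(t\text{ is not middle and }tx\in E_t)\ge\tfrac{p_t}2\Pr(x\in U'_t)+\tfrac{p_t}2\Pr(x\in U_t)\ge p_t\mu_t(x),$$
$$\Pr(t\text{ is middle and }xy\in E_t)\ge(1-p_t)\nu_t(xy).$$
Each edge lies in at most one $E_t$, so (3) follows. Hence $\sigma^*$ is feasible.

*Convexity.* The argument applies to any ordering of $[k]$, so every permutation of $\sigma^*$ is feasible. Suppose that $s$ is not coordinatewise at most a convex combination of these permutations. By the separation theorem, some $w\in\mathbb R_{\ge0}^k$ then satisfies $w\cdot s>w\cdot\sigma$ for every permutation $\sigma$ of $\sigma^*$. But if $\sigma$ is ordered in the same way as $w$, summation by parts and $k$-goodness give $w\cdot s\le w\cdot\sigma$. This contradiction shows that $s$ is feasible. ∎

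We next separate the edges used by the star parts from those used by the path parts. In an oriented graph, call a pair of distinct vertices *neutral* if no arc joins them.

**Lemma 7.** *For every $k$-good list there is a positive integer $q_0$ such that the following holds for every positive multiple $q$ of $q_0$. Put $Q=q^k$, and call the elements of $[k]\times\mathbb Z_q^k$ blocks. A block $B=(t,\gamma)$ is called active if $t\le h$, and we then write $(a_B,b_B,c_B)=(a_t,b_t,c_t)$.*

*There is an oriented graph on the blocks, and for each active $B$ a random triple of blocks $(X_B,Y_B,X'_B)$, such that:*

- **(B1)** *The out-neighbourhood $N^+(B)$ has size $a_BQ$, and $X_B$ is uniform on it.*
- **(B2)** *Each of $Y_B$ and $X'_B$ lies outside $N^+(B)\cup\{B\}$, and takes any given value with probability at most $1/((b_B+c_B)Q)$.*
- **(B3)** *The pairs $\{X_B,Y_B\}$ and $\{X'_B,Y_B\}$ are always neutral, and every neutral pair $P$ satisfies*
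$$\sum_{B\text{ active}}\Big(b_B\Pr(\{X_B,Y_B\}=P)+c_B\Pr(\{X'_B,Y_B\}=P)\Big)\le\frac1Q .$$

*Proof.* Apply Lemma 6, and let $q_0$ be a common denominator of the $\lambda_{xy}$. For each pair $x\ne y$, choose a partition
$$\mathbb Z_q=D_{xy}\sqcup D_{yx}\sqcup O_{xy},\qquad |D_{xy}|=\lambda_{xy}q,\quad |D_{yx}|=\lambda_{yx}q.$$
Here $O_{xy}=O_{yx}$ has size $o_{xy}q$, where $o_{xy}=1-\lambda_{xy}-\lambda_{yx}$. Draw an arc from $(x,\alpha)$ to $(y,\beta)$ when $x\ne y$ and $\alpha_y+\beta_x\in D_{xy}$. No pair receives arcs in both directions.

For an active block $B=(t,\gamma)$, choose $(x,y)$ according to $\pi_t$. Then $t,x,y$ are distinct. By (1) we have $0<\lambda_{tx},\lambda_{ty}<1$, and by (2) we have $o_{xy}>0$. Choose $(\xi,\zeta)\in\mathbb Z_q^2$ uniformly subject to $\xi+\zeta\in O_{xy}$. Define
$$X_B=(x,\alpha),\qquad Y_B=(y,\beta),\qquad X'_B=(x,\alpha'),$$
where $\alpha_y=\alpha'_y=\xi$ and $\beta_x=\zeta$. All other coordinates are chosen independently and uniformly, subject to
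$$\alpha_t+\gamma_x\in D_{tx},\qquad\beta_t+\gamma_y\notin D_{ty},\qquad\alpha'_t+\gamma_x\notin D_{tx}.$$

Each of $\xi$ and $\zeta$ is uniform on $\mathbb Z_q$. So each of the $\lambda_{tx}Q$ out-neighbours of $B$ with first coordinate $x$ equals $X_B$ with probability $\pi_t(x)/(\lambda_{tx}Q)=1/(a_tQ)$. This proves (B1).

Similarly, $Y_B$ avoids $N^+(B)\cup\{B\}$. Any other block with first coordinate $y$ equals $Y_B$ with probability $\pi_t(y)/((1-\lambda_{ty})Q)$, which is at most $1/((b_t+c_t)Q)$ by (1). The same holds for $X'_B$. This proves (B2).

The pairs in (B3) are neutral by construction. Now fix $t$, let $\gamma$ be uniformly random, and condition on $(x,y)$. Since $\gamma_x$ and $\gamma_y$ are independent and uniform, the constraints on $\alpha_t$ and $\beta_t$ average out. Hence $\{X_B,Y_B\}$ is uniform on the $o_{xy}Q^2$ neutral pairs with first coordinates $x$ and $y$. The same holds for $\{X'_B,Y_B\}$. For such a pair $P$, the sum in (B3) therefore equals
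$$\sum_{t\in[h]}Q\,(b_t+c_t)\frac{2\pi_t(x,y)}{o_{xy}Q^2},$$
which is at most $1/Q$ by (2). For pairs with equal first coordinates the sum is zero. ∎

## 4. Three embedding lemmas

### Cutting a tree

The first lemma refines the standard procedure for cutting a tree into small pieces. The set $S$ is the skeleton.

**Lemma 8.** *Let $J$ be a positive integer and $n\ge J^2$. Every rooted tree $T$ with at most $n$ vertices has a vertex partition $S\sqcup A\sqcup I\sqcup Z$ such that:*

- **(T1)** *$S$ contains the root, $|S|\le12n/J$, and every component of $T-S$ has at most $J^2$ vertices.*
- **(T2)** *$A$ is the set of vertices outside $S$ whose parents are in $S$.*
- **(T3)** *Every vertex outside $S$ with a child in $S$ lies in $Z$ and has only one such child. No edge joins $A$ to $Z$.*
- **(T4)** *$\sum_{z\in Z}\deg_T(z)\le2n/J$.*

*Proof.* Repeatedly take a lowest vertex whose remaining subtree has more than $J^2$ vertices, mark it, and delete that subtree. Finally mark the root. At most $2n/J^2$ vertices are marked, and removing them from $T$ leaves components of order at most $J^2$.

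Let $U$ be the subtree formed by the marked vertices and their ancestors. Let $S_0$ consist of the marked vertices and the vertices with at least two children in $U$. All leaves of $U$ are marked, so $|S_0|\le4n/J^2$.

Obtain $S_{j+1}$ from $S_j$ by adding the parents of all its vertices. The sets $S_{j+1}\setminus S_j$ are disjoint, and each has at most $|S_0|$ elements. For some $0\le j<J$, the degrees in $S_{j+1}\setminus S_j$ sum to at most $2n/J$. Start with $S=S_j$ and $Z=S_{j+1}\setminus S_j$.

While some $z\in Z$ has its parent or grandparent in $S$, put $z$ and its parent into $S$ and remove them from $Z$. Throughout this process $S_0\subseteq S\subseteq V(U)$, and the parent of each non-root vertex of $S$ lies in $S\cup Z$. At the end,
$$|S|\le(J+2)|S_0|\le12n/J.$$

Define $A$ by (T2). By the stopping rule, $A$ is disjoint from $Z$ and has no edge to $Z$. A vertex with two children in $S$ lies in $S_0$. Letting $I$ be the set of remaining vertices completes the proof. ∎

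Each component of $T-S$ contains exactly one vertex of $A$, namely its top vertex. Every edge of $T$ is of type $S$–$S$, $S$–$A$, $A$–$I$ or $I$–$I$, or has an end in $Z$.

### Packing skeletons with balanced weights

**Lemma 9.** *For every $\delta>0$ there is $\eta\in(0,1)$ such that the following holds for all sufficiently large $m$. Consider at most $m-\sqrt m$ forests, each with at most $\eta m$ vertices. Suppose that their vertices have nonnegative weights, and that each forest has total weight at most $w$, where $w>0$. Then the forests pack into $K_m$ so that each host vertex receives total weight at most $(1+\delta)w$.*

*Proof.* Assume $w=1$. Fix an integer $L\ge2/\delta$, and take $\eta$ small in terms of $L$. In each forest designate exactly $L$ vertices $x_1,\dots,x_L$ as *heavy*, including all vertices of weight greater than $1/L$. Add isolated vertices of weight zero if necessary. The *profile* of the forest is $(\lceil L^2\operatorname{weight}(x_j)\rceil)_{j\in[L]}$. There are at most $(L^2+1)^L$ profiles.

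For a profile shared by $r$ forests, reserve $M=r+2^{L+1}$ host vertices and identify them with $\mathbb Z_M$. For large $m$, these sets can be chosen disjoint. Map the vertex $x_j$ of the $i$th such forest to $i+2^j$.

The differences $2^j-2^{j'}$, for $j\ne j'$, are distinct and nonzero modulo $M$. So each forest is mapped injectively, and two forests share at most one host vertex so far. In particular, no edge is used twice. Each host vertex receives at most one vertex $x_j$ for each $j$, all from forests of one profile. Its weight is therefore at most $1+1/L$.

Give each forest vertex $x$ the *cost* $1+\deg(x)$. Each forest has total cost at most $4\eta m$. Embed the remaining vertices one at a time, in an order in which each has at most one earlier non-heavy neighbour. Place each on a host vertex that

1. has so far received weight at most $1+1/L$;
2. has so far received cost at most $\sqrt\eta\,m$;
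3. is not yet used by this forest;
4. is joined by unused edges to the images of the at most $L+1$ embedded neighbours.

These rules keep the weight of each host vertex at most $1+2/L\le 1+\delta$. They keep its cost at most
$$\max(4L\eta m,\ \sqrt\eta\,m+4\eta m)\le2\sqrt\eta\,m,$$
and the cost bounds the number of used edges at that vertex.

The total weight is at most $m$, so at least $m/(L+1)$ host vertices satisfy rule 1. Rules 2–4 exclude at most
$$4\sqrt\eta\,m+2\eta m+2(L+1)\sqrt\eta\,m<\frac m{L+1}$$
vertices. So a choice is always available. ∎

### A balanced version of König's theorem

The next proof cuts alternating paths and swaps colours on the pieces, a device familiar from dependent rounding of matchings [6].

**Lemma 10.** *Fix $C\ge1$ and let $n$ be sufficiently large. Consider a bipartite multigraph with at most $n$ vertices and maximum degree at most $\Delta$, where $\Delta\le Cn$ is a positive integer. Suppose its edges have weights in $[0,C]$ with sum $W$. Then its edges can be partitioned into at most $\Delta+n^{0.9}$ matchings, each of weight at most $W/\Delta+n^{0.9}$.*

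*Proof.* Start with a partition into $\Delta$ matchings. Put $\tau=W/\Delta$, and call a matching *overweight* if its weight exceeds $\tau+Cn^{0.6}$. While there is an overweight matching $M_1$, choose a matching $M_2$ of weight less than $\tau$ and perform the following round.

Discard each edge of $M_1\cup M_2$ independently with probability $n^{-1/2}$. The union consists of paths and cycles, with at most $n$ edges in all. So with probability at least $1-n\exp(-n^{0.1})$, every remaining component has at most $n^{0.6}$ edges. Abort if this fails.

If $M_1$ is still overweight, exchange the two matchings on one component at a time. Each exchange changes the weight of $M_1$ by at most $Cn^{0.6}$, and performing all of them would bring it below $\tau$. Stop as soon as $M_1$ is not overweight. Its weight is then greater than $\tau$, so it is never chosen again.

No round increases the number of overweight matchings. Each round either decreases that number or produces a matching that is never chosen again. Hence there are at most $2\Delta$ rounds, and the probability of aborting is $o(1)$.

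The number of discarded edges at any vertex is stochastically dominated by $\mathrm{Bin}(4\Delta,n^{-1/2})$. By Chernoff's bound, there is an outcome in which we do not abort and the discarded edges have maximum degree at most $n^{0.6}$. By König's theorem these edges form at most $n^{0.6}$ matchings. Split each into at most $\lceil n^{0.2}\rceil$ matchings with at most $n^{0.8}$ edges. This adds at most $n^{0.9}$ matchings, each of weight at most $Cn^{0.8}\le n^{0.9}$. ∎

## 5. Proof of Theorem 2

### 5.1 Reduction to at most $n$ trees

If there are more than $n$ trees, glue the two with fewest edges together at a vertex. A packing of the new family gives a packing of the old one. We claim that the new sequence of sizes is still $n$-admissible.

Its sum is unchanged. Suppose that the $j$ largest new terms violate the condition, with $j$ minimal. Then each of them exceeds $n-j$, and the merged term is one of them. The larger of the two merged terms therefore exceeds $(n-j)/2$, and so does every unmerged term. At least $n-j$ terms lie outside the $j$ largest. The total then exceeds
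$$\sum_{i\le j}(n-i)+\frac{(n-j)^2}2\ge\binom n2,$$
a contradiction.

We may therefore assume that there are at most $n$ trees $T_i$. By admissibility, each has at most $n$ vertices.

### 5.2 Constants, groups and blocks

Choose constants in the following order. All of them depend only on $\varepsilon$.

- Let $\ell=\lceil8/\varepsilon\rceil$, $k=\ell^5+7\ell^4$ and $\delta=1/(2\ell+2)$.
- There are finitely many $k$-good lists. Choose $q\ge2$ so that Lemma 7 applies to all of them, and put $Q=q^k$.
- Let $\eta$ be given by Lemma 9 for $\delta$.
- Let $J=\lceil12\ell^{10}Q/\eta\rceil$ and $\kappa=J^2$.

Asymptotic notation refers to $n\to\infty$ with these constants fixed. Put
$$m=\lceil n/(\ell^5Q)\rceil,\qquad u=Qm,$$
so that $n\le\ell^5u$.

Root each $T_i$ and apply Lemma 8 to obtain $S_i,A_i,I_i,Z_i$. Then $|S_i|\le\eta m$. Let $I_i^1$ be the set of vertices of $I_i$ with parents in $A_i$, and let $I_i^2=I_i\setminus I_i^1$. The tree has exactly $|I_i^1|$ edges of type $A$–$I$ and at most $|I_i^2|$ edges of type $I$–$I$.

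Define $\psi(z)=\ell^4\big(\lceil z/(\ell^4u)\rceil+1\big)$. The *type* of $T_i$ is
$$(a,b,c)=\big(\psi(|A_i|),\ \psi(|I_i^1|),\ \psi(|I_i^2|)\big).$$
The ceilings lie between $0$ and $\ell$. So there are at most $(\ell+1)^3$ types, and
$$|A_i|\le(1-2\delta)au,\qquad|I_i^1|\le(1-2\delta)bu,\qquad|I_i^2|\le(1-2\delta)cu.\tag{4}$$
Since the root is in $S_i$, we also have
$$a+b+c\le e(T_i)/u+6\ell^4.\tag{5}$$

Put $g=Q\lfloor m-\sqrt m\rfloor=(1-o(1))u$. Divide the trees of each type into *full* groups of $g$ trees and at most one smaller nonempty group. The number $h$ of groups is at most $n/g+(\ell+1)^3\le k$. Let $(a_t,b_t,c_t)$ be the type of group $t$, and let $s_t=a_t+b_t+c_t$.

This list is $k$-good. To see this, take $j$ groups, of which $j'$ are full, so that $j-j'\le(\ell+1)^3$. By admissibility, the trees in the full groups have at most $j'gn-(j'g)^2/2$ edges. Averaging (5) within each group, we find that the $j$ values $s_t$ sum to at most
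$$\begin{aligned}
j(\ell^5+6\ell^4)-\frac{j'^2g}{2u}
&\le j(\ell^5+6\ell^4+1)-\frac{j'^2}2\\
&\le j\big(\ell^5+6\ell^4+1+(\ell+1)^3\big)-\frac{j^2}2\\
&\le j\Big(k-\frac52\Big)-\frac{j^2}2=\sum_{i=1}^j(k-i-2).
\end{aligned}$$

Apply Lemma 7. Take disjoint vertex sets $V_B$ of size $m$, one for each of the $kQ$ blocks, and a further reserve set $V_0$ of size $u$. The total number of vertices is
$$(k+1)u\le(1+8/\ell)n\le(1+\varepsilon)n.$$
We pack the trees into the complete graph on these vertices.

Distribute the trees of group $t$ among the $Q$ blocks $(t,\gamma)$, with at most $m-\sqrt m$ trees *belonging* to each block. For an active block $B$, put
$$W_B=\bigcup_{X\in N^+(B)}V_X.$$
By (B1), $|W_B|=a_Bu$.

### 5.3 Embedding the skeletons

Fix an active block $B$. For each tree $T_i$ belonging to $B$, weight each vertex of $S_i$ by its number of children in $A_i$. By (4) and Lemma 9, the forests $T_i[S_i]$ pack into the complete graph on $V_B$ so that each host vertex receives weight at most
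$$(1+\delta)(1-2\delta)a_Bu\le(1-\delta)a_Bu.\tag{6}$$
Do this for every active block.

### 5.4 Embedding the sets $A_i$

Again fix an active block $B$. Form a bipartite multigraph whose sides are $V_B$ and the set of trees belonging to $B$. For each such tree $T_i$ and each $x\in A_i$, add an edge from $T_i$ to the image of the parent of $x$. Weight this edge by the number of children of $x$, which is at most $\kappa$.

By (4) and (6), the maximum degree is at most $\Delta=a_Bu-\lceil n^{0.9}\rceil$. The total weight is $\sum_i|I_i^1|\le(1-2\delta)mb_Bu$. Lemma 10 therefore partitions the edges into exactly $a_Bu$ matchings, some possibly empty, each of weight at most
$$(1-2\delta+o(1))\,m\,b_B/a_B.\tag{7}$$

Assign these matchings to the vertices of $W_B$ by a uniformly random bijection. Embed each $x\in A_i$ at the vertex assigned to the matching containing its edge.

Each matching has at most one edge at $T_i$, so each tree is embedded injectively. Each matching has at most one edge at a vertex of $V_B$, so no edge between $V_B$ and $W_B$ is used twice. Different blocks $B$ use different edges, because the graph of Lemma 7 is oriented. All edges of types $S$–$S$ and $S$–$A$ are now packed.

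For $x\in A_i$, let $C_x$ be its component in $T_i-S_i$. Define three functions on $A_i$, with values in $[0,\kappa]$:

- $f_1(x)$ is the number of vertices of $C_x\cap I_i$ at odd distance from $x$;
- $f_2(x)$ is the number of vertices of $C_x\cap I_i$ at even distance from $x$;
- $f_3(x)$ is the number of $I$–$I$ edges in $C_x$.

For $X\in N^+(B)$, the matchings assigned to $V_X$ form a uniformly random set of $m$ of the $a_Bu$ matchings. Each matching corresponds to at most one vertex of $A_i$. By Hoeffding's inequality, the bound
$$\sum_{x\in A_i\text{ embedded in }V_X}f_r(x)\le\frac1{a_BQ}\sum_{x\in A_i}f_r(x)+n^{2/3}\tag{8}$$
fails with probability $\exp(-\Omega(n^{1/3}))$. There are $O(n)$ choices of $(i,X,r)$ in all, so we can fix bijections for which (8) always holds. Note that $1/(a_BQ)=\Pr(X_B=X)$.

### 5.5 Random placements of the components

Call the vertices of $S_i\cup A_i$ *fixed* and those of $I_i\cup Z_i$ *free*. Let $\mathcal C$ be the set of components $C_x$ with at least two vertices, over all trees.

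Suppose that $C_x\in\mathcal C$ lies in a tree $T_i$ belonging to $B$, and that $x$ is embedded in $V_X$. We define a random *placement* of its free vertices. Draw $(Y,X')$ from the distribution of $(Y_B,X'_B)$ conditioned on $X_B=X$. Then use independent uniformly random injections to map

- the vertices of $C_x\cap I_i$ at odd distance from $x$ into $V_Y$;
- the vertices of $C_x\cap I_i$ at even distance from $x$ into $V_{X'}$;
- the vertices of $C_x\cap Z_i$ into $V_0$.

A placement uses two kinds of *resources*. It uses the *slot* $(i,v)$ whenever it maps a free vertex to $v$. It also uses the host edges that are images of edges of $T_i$ incident with free vertices of $C_x$. By (T3), it uses at most $3\kappa$ resources.

By (B2), the placement avoids $V_B\cup W_B$, which contains the images of all fixed vertices of $T_i$. By (B3), each host edge it uses either meets $V_0$ or joins the two blocks of a neutral pair. No such edge has been used before. **It therefore suffices to choose one placement of each component in $\mathcal C$ so that no resource is used twice.**

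The *load* of a resource is the sum, over $\mathcal C$, of the probability that the random placement uses it. The *joint load* of two resources is the sum of the probabilities that it uses both.

**Claim 1.** *Every resource has load at most $1-\delta$.*

*Proof.* There are four cases.

*Slots outside $V_0$.* Let $v\in V_Y$, and let $T_i$ belong to $B$. Apply (8) for $f_1$ and $f_2$, and sum over $X$. The load of $(i,v)$ is at most
$$\frac1m\Big(\Pr(Y_B=Y)\sum_{x\in A_i}f_1(x)+\Pr(X'_B=Y)\sum_{x\in A_i}f_2(x)\Big)+o(1).$$
By (B2) and (4), this is at most
$$\frac{|I_i|}{(b_B+c_B)u}+o(1)\le1-2\delta+o(1).$$

*Edges not meeting $V_0$.* Let $v\in V_X$ and $w\in V_Y$, where $P=\{X,Y\}$ is neutral. Consider the trees belonging to one active block $B$.

If $X\notin N^+(B)$, none of their $A$–$I$ edges has its $A$-end at $v$. Otherwise the number of such edges is bounded by (7), and each is mapped to $vw$ with probability
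$$\frac1m\Pr(Y_B=Y\mid X_B=X)=\frac{a_BQ}m\Pr(X_B=X,\ Y_B=Y).$$
The same applies with $v$ and $w$ exchanged. So the $A$–$I$ edges contribute at most
$$(1-2\delta+o(1))\,Q\,b_B\Pr(\{X_B,Y_B\}=P).$$

By (8) for $f_3$, the expected number of $I$–$I$ edges of $T_i$ mapped between $V_X$ and $V_Y$ is at most
$$|I_i^2|\Pr(\{X'_B,Y_B\}=P)+O(n^{2/3}).$$
This expectation is shared equally among the $m^2$ host edges. At most $m$ trees belong to $B$, so by (4) their $I$–$I$ edges contribute at most
$$(1-2\delta)\,Q\,c_B\Pr(\{X'_B,Y_B\}=P)+o(1).$$
Summing over the boundedly many blocks $B$ and applying (B3) gives load at most $1-2\delta+o(1)$.

*Slots in $V_0$.* By (T4), the load is $|Z_i|/u\le2\ell^5/J\le1/4$.

*Edges meeting $V_0$.* By (T4), at most $2n^2/J$ tree edges have an end in some $Z_i$. If both ends of such an edge are free, it is mapped to a given host edge with probability at most
$$\max\Big(\frac1{um},\ \frac2{u(u-1)}\Big)=\frac1{um}.$$
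These edges contribute at most $2n^2/(Jum)\le2\ell^{10}Q/J\le1/4$.

Every other such edge joins a skeleton vertex to its parent. A host vertex is the image of at most $m$ skeleton vertices, so these edges contribute at most $m/u=1/Q\le1/4$. The load is thus at most $1/2$. ∎

**Claim 2.** *A given component uses a given resource with probability $O(1/n)$. Any two distinct resources have joint load $O(1/n)$.*

*Proof.* We use three facts. The first follows from the definition of a placement, and the others from (T2) and (T3).

1. A random placement covers $j$ given host vertices by free vertices with probability $O(n^{-j})$.
2. Each free vertex has at most one fixed neighbour. For a vertex of $I_i$ this can only be its parent, and for a vertex of $Z_i$ only its unique child in $S_i$.
3. Each fixed vertex has free neighbours in at most one component. For a vertex of $A_i$ this is its own component, and for a vertex of $S_i$ it is the component of its parent.

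The first assertion follows from fact 1.

For the second, let $U$ be the set of host vertices occurring in the two resources, so $|U|\le4$. Call a component *special* if one of its free vertices has a fixed neighbour embedded in $U$. By fact 3, each tree has at most four special components. A non-special component can use both resources only by covering all of $U$ with free vertices.

Suppose that one resource is a slot. Two slots of different trees have joint load zero. In the remaining cases $|U|\ge2$, and only one tree contributes. Its special components contribute $O(1/n)$ each. Its at most $n$ other components contribute $O(n^{-2})$ each.

Suppose that both resources are edges, so $|U|\ge3$. The at most $n^2$ non-special components contribute $O(n^{-3})$ each. By fact 2, a placement using both edges covers at least two vertices of $U$ by free vertices. So the at most $4n$ special components contribute $O(n^{-2})$ each. ∎

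### 5.6 Completing the packing

Let $\mathcal R$ be the set of resources, and define a multi-hypergraph on $\mathcal C\sqcup\mathcal R$ as follows. For each component $C\in\mathcal C$ and each placement of $C$, of probability $p$ say, take $\lfloor pn^{\kappa+2}\rfloor$ copies of the edge consisting of $C$ and the resources used by the placement.

Each edge has at most $3\kappa+1$ vertices. A component has $O(n^\kappa)$ placements, so its degree is $(1-o(1))n^{\kappa+2}$. By Claim 1, every resource has degree at most
$$D=\lceil(1-\delta)n^{\kappa+2}\rceil.$$
By Claim 2, all codegrees are $O(n^{\kappa+1})$. For large $n$, this is at most $D^{1-\beta}$ with $\beta=1/(2\kappa+4)$.

Since $\delta$ is a positive constant, Theorem 5 applies for large $n$ and gives a matching covering $\mathcal C$. This matching selects one placement of each component, with no resource used twice. Together with the embeddings of Sections 5.3 and 5.4, it packs all the trees. ∎

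## 6. Concluding remarks

We have not proved the exact tree packing conjecture. Without a degree restriction, the exact conjecture for large $n$ is equivalent to the conjecture for every $n$. Indeed, a spanning star uses all edges at one vertex, so adding larger stars to any counterexample gives counterexamples of every larger order.

Two questions remain natural. First, do the *largest* $(1-o(1))n$ trees always pack into $K_n$ itself? This would strengthen both Theorem 1 and the theorem of Janzer and Montgomery. Second, does Theorem 2 hold with $\varepsilon=0$? This would contain the conjectures of both Gyárfás and Ringel.
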